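\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{{\rm op}}

\begin{document}
\title{Automorphisms of skew fields of Sklyanin type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For generic shift parameter, the difference operators of van Diejen type
generate a skew field isomorphic to the function field of a Sklyanin
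projective plane. We determine the isomorphisms between such skew fields.
Up to an inner automorphism, each of them comes from an equivalence between
iterated blow-ups of the two planes, and it is a product of quadratic
transformations and an isomorphism of planes. These are noncommutative
versions of Zariski's factorization theorem and of the Noether--Castelnuovo
theorem. We also prove that every endomorphism of such a skew field is an
automorphism. The results hold for every smooth elliptic curve and every
translation of infinite order.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Lambda=\Z+\tau\Z$ be an elliptic lattice and let $\eta\notin\Q\Lambda$.
The representation $\cD(\mu)$ of the Sklyanin algebra is generated by the
operators
\begin{equation}\label{gen}
f(z)\exp(\eta\partial_z)+(z\to-z),\qquad
f(z+1)=f(z),\quad f(z+\tau)=\mu f(z),
\end{equation}
where $f$ is holomorphic except for simple poles in $\Lambda/2$. Rains and
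Ruijsenaars~\cite{RR13} described $\cD(\mu)$ by pole and residue conditions
and identified its quadratic elements with the van Diejen operators. They also
showed that the generators are intertwined by the product of elliptic gamma
functions
\begin{equation}\label{ker}
K(z,y)=G(\pm z\pm y-\gamma).
\end{equation}

Two kinds of transformation act on these operators once fractions are
admitted: conjugation by elliptic gamma functions, and the generalized Fourier
transformation with kernel~\eqref{ker}. Together they produce the Weyl groups
of type $E_n$ that underlie the symmetries of the van Diejen operator and the
elliptic Painlev\'e equation~\cite{Rai16,Rai18}. The question behind this paper
is whether the skew field of fractions of the even part of $\cD(\mu)$ has any
further symmetries.

This is a basic question of noncommutative birational geometry
(see~\cite{Art97,SV01} for that program). The skew field is the function field
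of a noncommutative quadric, and hence also the function field $\C(X)$ of a
Sklyanin plane~$X$, cf.~\cite{VdB01,PV16,Rai16}. Van den Bergh~\cite{VdB01}
defined blow-ups of $X$ at points of its elliptic curve $E$, and they have the
same function field as $X$. Presotto and Van den Bergh~\cite{PV16} constructed
quadratic transformations between planes. Rains~\cite{Rai16,Rai19} developed the
geometry of the blow-ups and analyzed the isomorphisms between them, and
Rogalski, Sierra and Stafford~\cite{RSS20} studied minimal models by
ring-theoretic means. What has been missing, to our knowledge, is the passage
from an abstract isomorphism of skew fields to geometry. In the commutative
case one takes the closure of the graph. There is no such construction here, and
even an inner automorphism can have poles along a curve of arbitrary degree.

Our principal result supplies this passage. Every $\C$-algebra isomorphism
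$\C(X')\to\C(X)$ is induced, up to an inner automorphism, by an equivalence
\begin{equation}
\coh Y'\simeq\coh Y
\end{equation}
between iterated blow-ups $Y'\to X'$ and $Y\to X$ (Theorem~\ref{zar}). It
follows that the isomorphism is a product of quadratic transformations, an
isomorphism of planes and an inner automorphism (Theorem~\ref{noe}). The
commutative counterpart is Pan's theorem on Cremona transformations preserving
a smooth cubic~\cite{Pan07}. In the language of difference operators, the
answer to the above question is that there are no further symmetries, cf.\
Subsection~5.3.

A second main result is that every $\C$-algebra endomorphism of $\C(X)$ is an
automorphism (Theorem~\ref{dix}). This birational form of Dixmier's conjecture
is false for the skew field of the Weyl algebra, as the map $x\mapsto x^2$,
$\partial\mapsto(2x)^{-1}\partial$ shows. It is also false for the skew field of
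the quantum plane~\cite{Fry14}. The automorphism problem for those two skew
fields (cf.~\cite{AD95,AC99}) is not addressed here, since we use the
smoothness of~$E$. For other recent work on Sklyanin skew fields we refer
to~\cite{LT26}.

The paper is organized as follows. Section~2 states the results on
noncommutative surfaces that we take from the literature, and derives some
consequences for sheaves disjoint from $E$. These sheaves form a category of
finite length that satisfies two-dimensional Calabi--Yau duality, and the
proof rests on this fact.

In Section~3 we lift a homomorphism of skew fields to a functor between derived
categories of blow-ups. Further blow-ups turn it into a functor that takes each
point of $E$ to itself. In Section~4 we remove the superfluous components of
this functor, and Calabi--Yau duality then forces it to be an equivalence. The
removal resembles the intermediate extension of~\cite{BBD82}. The idea of
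treating an automorphism as a bimodule of minimal growth goes back to
Belov-Kanel and Kontsevich~\cite{BK05} in the case of Weyl algebras.

Section~5 contains the main theorems. Appendix~A is devoted to the proof of
Lemma~\ref{almost}, and Appendix~B to the uniqueness of the valuation along
$E$, which is due to Artin~\cite{Art97}.

\section{Preliminaries}

A \emph{plane} $X$ is the noncommutative projective scheme of a
three-dimensional Sklyanin algebra $S$ over $\C$, associated with a smooth
elliptic curve $E$ and a translation of infinite order. A \emph{surface} is the
last member $Y=Y_m$ of a tower of blow-ups
\[
Y_m\xrightarrow{\pi_m}\cdots\xrightarrow{\pi_1}Y_0=X
\]
with arbitrary, possibly repeated, centers on $E$. We put $m(Y)=m$. Sheaves are
coherent unless stated otherwise, and $\D(Y)$ is the bounded derived category.
Functors between derived categories are always dg functors, so that natural
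transformations have cones.

\subsection{Planes and their blow-ups}

We use the following known results without proof. For planes they are
in~\cite{ATV90,ATV91}, and for blow-ups in~\cite{VdB01,Rai16,Rai19}.

\medskip\noindent
(P1) \emph{The curve.} The category $\coh Y$ is noetherian and abelian, with
finite-dimensional Ext groups, and $\D(Y)$ has a full exceptional collection of
length $m+3$. There is an autoequivalence $\Theta$ of $\coh Y$, the twist by
$-E$, such that $\Theta[2]$ is the Serre functor, and there is a natural
transformation $g\colon\Theta\to\id$. The sheaves on which $g$ vanishes form a
copy of $\coh E$. The inclusion $i_*$ and its derived left adjoint $i^*$ give
triangles
\[
\Theta Z\xrightarrow{g}Z\to i_*i^*Z .
\]
The functor $\Theta$ lowers the degree of a line bundle on $E$ by $9-m$, and
$\Theta\cO_p=\cO_{p^+}$. Here $p^+=p+\delta$, where $\delta$ has infinite order
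and is the same for all $Y_j$.

\medskip\noindent
(P2) \emph{Numerical invariants.} An object has a rank, equal to that of its
restriction $i^*$, and a class $c_1$ in the lattice with orthogonal basis
$h,e_1,\dots,e_m$, where $h^2=1$ and $e_j^2=-1$. Both are additive. Line bundles
on $E$ have class $E=3h-\sum e_j$. Sheaves of rank zero are called
\emph{torsion}, and for them $\chi(F,F')=-c_1(F)\cdot c_1(F')$. The torsion
sheaves with $c_1=0$ are the finite extensions of point sheaves $\cO_p$,
$p\in E$. They are called \emph{zero-dimensional}.

\medskip\noindent
(P3) \emph{Line bundles.} For each class $\xi$ there is a line bundle
\begin{equation}\label{lb}
\cO(\xi)=\Theta^{k_m}\pi_m^*\cdots\Theta^{k_1}\pi_1^*\cO(k_0),
\end{equation}
with the $k_j$ linear in $\xi$. It is a torsion-free sheaf whose restriction to
$E$ is a line bundle. There is an \emph{ample} class $H$, with the following
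properties. If $F$ is torsion and not zero-dimensional, then $H\cdot c_1(F)>0$.
For any sheaf $F$ and all large $n$, the sheaf $F$ is a quotient of a sum of
copies of $\cO(-nH)$ and $\Ext^{>0}(\cO(-nH),F)=0$. For torsion $F$ we have
$\chi(\cO(-nH),F)=nH\cdot c_1(F)+{\rm const}$.

\medskip\noindent
(P4) \emph{Duality.} There is an opposite surface $Y^\op$, with the same curve,
the same ample classes and translation $-\delta$, and an anti-equivalence
$Z\mapsto Z^\vee$ from $\D(Y)$ to $\D(Y^\op)$. It commutes with pullback under
blow-ups, and $i^*$ turns it into ordinary duality on $E$. It takes $\cO(\xi)$
to $\cO(-\xi)$ and $\cO_p$ to $\cO_{p^+}[-2]$. A torsion sheaf without
zero-dimensional subsheaves is taken to a sheaf of the same kind, placed in
degree~$1$.

\medskip\noindent
(P5) \emph{One blow-up.} Let $\pi\colon\tilde Y\to Y$ have center $p$. The
derived pullback $\pi^*$ is fully faithful and right exact, $i^*\pi^*\cong i^*$,
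and $\pi^*\cO_q=\cO_q$ for $q\ne p$. Its image is the category of all $Z$ with
$\RHom(Z,e)=0$, where $e=\cO_e(-1)$ is an exceptional torsion sheaf. We have
$i^*e=\cO_{p^+}$, and all proper quotients of $e$ are zero-dimensional. There is
a morphism $\kappa\colon e\to\pi^*\cO_p[-1]$ that induces isomorphisms
\begin{equation}\label{glue}
\RHom(\cO_p[-1],Z)\cong\RHom(e,\pi^*Z),
\end{equation}
and $i^*\kappa[1]$ is the truncation map $\cO_{p^+}[1]\to i^*\cO_p$. The
composite of $\kappa$ with the pullback of the connecting map
$\cO_p[-1]\to\cO_E$ fits in a triangle
\begin{equation}\label{total}
e\to\pi^*\cO_E\to\cO_E .
\end{equation}

\noindent
(P6) \emph{The function field.} The quotient of $\coh Y$ by the torsion sheaves
is the category of finite-dimensional vector spaces over a skew field $\C(Y)$,
and blow-ups do not change it. We call the image of an object its \emph{generic
fiber}. Torsion-free sheaves of rank one embed in a quasi-coherent sheaf $\cK$
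with endomorphism ring $\C(Y)$. The fractions $b^{-1}a$, where $a,b\in S$ have
equal degree and $b\notin gS$, form a discrete valuation ring $R\subset\C(X)$,
the local ring along $E$. Its residue field is $\C(E)$, on which conjugation by
a uniformizer acts as translation by $\delta$ (with a fixed sign convention).

\medskip\noindent
(P7) \emph{The plane.} Put $S_{kn}=\Hom(\cO(k),\cO(n))$, $W_n=S_{n,n+1}$ and
$\cL_n=i^*\cO(n)$. We have $\Theta\cO(n+3)=\cO(n)$, so $g$ gives elements
$g_n\in S_{n,n+3}$. The quotient of $(S_{kn})$ by these elements is the algebra
$(\Hom(\cL_k,\cL_n))$, and $\deg\cL_n=3n$. Let $W_{n,p}\subset W_n$ be the
two-dimensional subspace vanishing at $p$. Then
\begin{equation}\label{W}
\begin{gathered}
W_{n+1,p}W_n=W_{n+1}W_{n,p},\qquad g_n\in S_{n+1,n+3}W_{n,p},\\
g_{n+1}W_{n,p^+}=W_{n+3,p}\,g_n ,
\end{gathered}
\end{equation}
and there are resolutions
\begin{equation}\label{res}
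0\to\cO(n)\to\cO(n+1)^2\to\cO(n+2)\to\cO_p\to0,
\end{equation}
whose first two maps are given by bases of $W_{n,p^+}$ and $W_{n+1,p}$. Any
three consecutive $\cO(n)$ form a full strong exceptional collection.

\medskip
We fix inclusions $\cO(n)\subset\cO(n+1)\subset\cK$. Then the $S_{kn}$ with
$k\le n$ are subspaces of $R$ that contain $1$ and generate $\C(X)$, and each
$g_n$ is a uniformizer. A \emph{system} is a family of objects $L_n$ of an
abelian category, with $n$ in an interval, together with maps
$S_{kn}\otimes L_k\to L_n$ compatible with composition. By (P7), three
consecutive terms of a system of sheaves define a functor on $\D(X)$ that takes
$\cO(n)$ to $L_n$ for these three values of $n$, uniquely up to isomorphism.

By (P1), functors between the categories $\D(Y)$ have both adjoints and bounded
cohomological amplitude. By~\eqref{glue}, the category $\D(\tilde Y)$ is glued
from $\D(Y)$ and $\D(\C)$ along a representable bimodule (cf.~\cite{KL15}).
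The Yoneda lemma therefore gives the following \emph{extension principle}.
Extensions $\tilde\Psi$ to $\D(\tilde Y)$ of a functor $\Psi$ on $\D(Y)$
correspond, up to isomorphism, to pairs
\begin{equation}\label{pair}
(N,\ u\colon N\to\Psi\cO_p[-1]),\qquad N=\tilde\Psi e,\quad u=\tilde\Psi\kappa .
\end{equation}

\subsection{Sheaves disjoint from the curve}

For a sheaf $F$ put $F|_E=H^0(i^*F)$ and $T(F)=H^{-1}(i^*F)$. These are the
cokernel and kernel of $g$. For a complex $Z$ we have exact sequences
\begin{equation}\label{ss}
0\to H^j(Z)|_E\to H^j(i^*Z)\to T(H^{j+1}(Z))\to0 .
\end{equation}
A sheaf is \emph{supported on $E$} if a power of $g$ kills it. We denote by
$\coh U$ the quotient of $\coh Y$ by these sheaves. Torsion sheaves have finite
length in $\coh U$, by (P3). Morphisms in $\coh U$ form the spaces
$\varinjlim\Hom(\Theta^kF,F')$, when $T(F')=0$, and these have countable
dimension. Hence simple objects of $\coh U$ have endomorphism ring $\C$.

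Let $\cC=\cC(Y)$ be the category of sheaves with $F|_E=0$, and let $\D_\cC$ be
the category of complexes with $i^*Z=0$.

\begin{lemma}\label{C}
{\rm(i)} $\cC$ is a Serre subcategory of finite length, and $\D_\cC$ consists of
the complexes with cohomology in $\cC$. A complex lies in $\D_\cC$ if and only
if it is orthogonal, on either side, to all $\cO_p$. It is then orthogonal on
both sides to all sheaves supported on $E$. For $M\in\cC$ and any $Z$,
\begin{equation}\label{CY}
\Hom(M,Z[j])^*\cong\Hom(Z,M[2-j]).
\end{equation}
{\rm(ii)} Let $Z\in\D_\cC$ have its lowest and highest nonzero cohomology in
degrees $a$ and $b$. Then there are composition factors $M_1,M_2$ of its
cohomology with $\Hom(Z,M_1[-b])\ne0$ and $\Hom(Z,M_2[2-a])\neq0$.

\noindent
{\rm(iii)} For $0\ne N\in\cC$ and large $n$, the complex $\RHom(\cO(nH),N)$ is
concentrated in degree $1$ and has dimension at least $n-O(1)$.

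\noindent
{\rm(iv)} For a blow-up $\pi$, the functor $\pi^*$ takes $\cC(Y)$ to
$\cC(\tilde Y)$ and preserves lengths.
\end{lemma}

\begin{proof}
If $F|_E=0$, the maps $F\to\Theta^{-k}F$ are onto. Their kernels stabilize, so
$g$ is an isomorphism on $F$ and $i^*F=0$. It follows that $\cC$ is a Serre
subcategory. It consists of torsion sheaves and contains no point, so it has
finite length. The rest of (i) follows from~\eqref{ss}, adjunction and Serre
duality.

For (ii), take a simple quotient $M_1$ of $H^b(Z)$ and a simple subsheaf $M_2$
of $H^a(Z)$, and use~\eqref{CY}. For (iii), note that by (P4) and~\eqref{CY} the
complex is dual to $\RHom(\cO(-nH),N^*)[1]$, where $N^*=N^\vee[1]$ belongs to
$\cC(Y^\op)$.

To prove (iv), we first observe that $\pi^*$ is right exact and commutes with
duality, so it is exact on $\cC$. The sheaf $e$ has no nonzero subsheaf or
quotient in $\cC$. By~\eqref{CY}, the functor $\RHom(-,e)$ is therefore
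concentrated in degree $1$ on $\cC(\tilde Y)$. It vanishes on $\pi^*M$, hence on
every subsheaf of $\pi^*M$. Each such subsheaf is thus the pullback of an object
of $\D_\cC$, which by exactness is a subsheaf of $M$.
\end{proof}

We call a torsion-free sheaf $L$ a \emph{lattice} if $i^*L$ is a line bundle.

\begin{lemma}\label{shape}
{\rm(i)} If $i^*Z$ is a line bundle, then $H^j(Z)$ for $j\neq0$ and the torsion
subsheaf of $H^0(Z)$ belong to $\cC$. In particular, $H^0(Z)/{\rm torsion}$ is a
lattice. If moreover $\RHom(M,Z)$ lies in degrees $1$ and $2$ for all $M\in\cC$,
then $Z$ is a lattice.

\noindent
{\rm(ii)} If $i^*Z\cong i^*\cO_p$, then $T(H^{-1}(Z))=0$, and one of the
following holds:

{\rm(a)} $Z\cong\cO_p\oplus Z_1$ with $Z_1\in\D_\cC$;

{\rm(b)} the restriction of $\tau_{\le-1}Z\to Z$ to $E$ is the truncation
$\cO_{p^+}[1]\to i^*\cO_p$.
\end{lemma}

\begin{proof}
In (i), the assertion for $j\ne0$ follows from~\eqref{ss}. If $F$ is the torsion
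subsheaf of $H^0(Z)$, then $T(F)=0$, so $F|_E$ has rank zero. It embeds in a
line bundle and hence vanishes. Under the last hypothesis, cohomology in
negative degrees and torsion in degree $0$ are excluded by the vanishing of
$\Hom(M,Z[j])$ for $j\le0$. Cohomology in positive degrees is excluded
by~\eqref{CY}.

In (ii), the sequences~\eqref{ss} give $T(H^{-1}(Z))=0$ and $H^j(Z)\in\cC$ for
$j\neq0,-1$. If $H^{-1}(Z)|_E\ne0$, we get (b). Otherwise $H^{-1}(Z)\in\cC$, and
$F=H^0(Z)$ satisfies $F|_E=\cO_p$ and $T(F)=\cO_{p^+}$. Let $F_0\subset F$ be
the largest subsheaf supported on $E$. It is zero-dimensional, because $T(F_0)$
is. Then $i^*(F/F_0)$ is a sheaf of rank and degree zero, so $F/F_0\in\cC$. If
the composition factors of $F_0$ are the $\cO_{q_j}$, we obtain an equality of
divisors $\sum(q_j-q_j^+)=p-p^+$. Since $\delta$ has infinite order, this
forces $F_0=\cO_p$. Now (a) follows by orthogonality.
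\end{proof}

\section{Functors associated with a homomorphism}

Let $X'$ and $X$ be planes, with local rings $R'$ and $R$ along their curves. A
$\C$-algebra homomorphism
\[
\phi\colon\C(X')\to\C(X)
\]
is \emph{immediate} if it maps $R'$ into $R$, takes uniformizers to uniformizers
and induces an isomorphism of residue fields. In this section and the next we
fix an immediate $\phi$, which is not assumed to be onto. We use it to identify
the two curves. By (P6), the two translations $\delta$ then agree. The notation
of (P7) refers to $X'$ from now on, and $Y'$, $Y$ denote iterated blow-ups of
$X'$, $X$.

A functor $\Psi\colon\D(Y')\to\D(Y)$ is \emph{admissible} if $i^*\Psi\cong i^*$.
An admissible functor is \emph{almost regular} if $\Psi\cO_p\cong\cO_p$ for all
but finitely many $p$, and \emph{regular} if this holds for all $p$. These three
notions are preserved by duality, i.e., by passing to
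$Z\mapsto(\Psi(Z^\vee))^\vee$.

We say that $\Psi$ \emph{induces $\phi$} if, on objects pulled back from $X'$,
taking generic fibers turns it into extension of scalars along $\phi$. It
suffices to check this on the system formed by three consecutive $\cO(n)$.
Finally, a \emph{modification} of $\Psi$ is a functor linked to $\Psi$ by a
chain of natural transformations whose cones take values in $\D_\cC$.
Modifications preserve admissibility and the property of inducing $\phi$.

\begin{lemma}\label{adm}
There are a blow-up $Y$ of $X$, with $m(Y)$ as large as desired, and an
admissible functor $\D(X')\to\D(Y)$ inducing $\phi$.
\end{lemma}

\begin{proof}
The subsheaves $L_n=\phi(S_{0n})\cO_X$ of $\cK$, for $n=0,1,2$, form a system.
It defines a functor $\Psi\colon\D(X')\to\D(X)$ that induces $\phi$. Since
$\phi$ is immediate, the systems $(i^*L_n)$ and $(\cL_n)$ agree at the generic
point of $E$. For a sufficiently large divisor $\Delta$, they therefore both
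contain $(\cL_n(-\Delta))$ with quotient of finite length. So we can pass from
the first system to the second in finitely many steps. Each step replaces a
system by a subsystem or an extension, where the quotient is a single point
sheaf at a single index $n$.

Each step can be realized on a blow-up. Indeed, if $\pi$ has center $p$, then
$\RHom(\pi^*Z,e)=0$, and by Serre duality $\RHom(e,\Theta\pi^*Z)=0$. Hence
restriction gives isomorphisms
\begin{align*}
\RHom(\pi^*Z,\Theta^{-1}e)&\cong\RHom_E(i^*Z,\cO_p),\\
\RHom(e,\pi^*Z)&\cong\RHom_E(\cO_{p^+},i^*Z).
\end{align*}
Let $\sigma_n\colon\D(X')\to\D(\C)$ be given by the system that is $\C$ at $n$
and $0$ at the other two indices. A morphism $i^*\Psi\to\sigma_n\otimes\cO_p$
lifts to $\pi^*\Psi\to\sigma_n\otimes\Theta^{-1}e$, and we take the fiber. A
morphism $\sigma_n\otimes\cO_{p^+}[-1]\to i^*\Psi$ lifts to
$\sigma_n\otimes e[-1]\to\pi^*\Psi$, and we take the cone. Neither operation
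changes generic fibers, so we end with an admissible functor inducing $\phi$.
Pulling it back to further blow-ups increases $m(Y)$.
\end{proof}

The next lemma removes the part of $\Psi\cO_p$ that is disjoint from $E$, for
all but finitely many $p$. It is proved in Appendix~A.

\begin{lemma}\label{almost}
An admissible functor $\D(X')\to\D(Y)$ inducing $\phi$ has an almost regular
modification.
\end{lemma}

To deal with the remaining points, let $\Psi\colon\D(Y')\to\D(Y)$ be almost
regular. The map $i^*\Psi i_*\cong i^*i_*\to\id$ is adjoint to a natural
transformation $\beta$, and we define $\Gamma\colon\D(E)\to\D(Y)$ by the
triangle
\begin{equation}\label{Gam}
\Gamma\to\Psi i_*\xrightarrow{\beta}i_* .
\end{equation}
Since $\beta$ is nonzero on each $\cO_p$, the functor $\Gamma$ kills $\cO_p$ for
all $p$ outside a nonempty finite set. It therefore factors through the derived
category of the semilocal ring $A$ of $E$ at this set. In particular, $A$ acts
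on $\Gamma(\cO_E)$, and $\Gamma(\cL)\cong\Gamma(\cO_E)$ for every line bundle
$\cL$ on $E$.

\begin{lemma}\label{defect}
The object $i^*\Gamma(\cO_E)$ is a sheaf of length $m(Y)-m(Y')$. In particular,
$m(Y)\ge m(Y')$, and $\Gamma$ takes values in $\D_\cC$ if equality holds. If
$m(Y)>m(Y')$, then some $\Psi\cO_p$ satisfies alternative {\rm(b)} of
Lemma~\ref{shape}.
\end{lemma}

\begin{proof}
Evaluate $i^*\beta$ on a line bundle $\cL$. On $H^0$ it is an isomorphism. On
$H^{-1}$ it is a map between line bundles of degrees $\deg\cL-9+m(Y')$ and
$\deg\cL-9+m(Y)$. This map is nonzero, since the fiber $i^*\Gamma(\cL)$ does not
depend on $\cL$. The fiber is thus its cokernel, which has the stated length.

If every $\Psi\cO_p$ satisfies (a), then $i^*\Gamma$ kills all points. The field
$\C(E)$ then acts on $i^*\Gamma(\cO_E)$. This object has a finite-dimensional
endomorphism algebra, so it vanishes.
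\end{proof}

\begin{lemma}\label{reg}
There are blow-ups $Y'$ and $Y$, with $m(Y')=m(Y)$ as large as desired, and a
regular functor $\D(Y')\to\D(Y)$ inducing $\phi$.
\end{lemma}

\begin{proof}
We start from the functor given by Lemmas~\ref{adm} and~\ref{almost}. Suppose
$m(Y)>m(Y')$. We blow up $Y'$ at a point $p$ for which (b) holds, and extend
$\Psi$ by the pair~\eqref{pair} with
\[
N=(\tau_{\le-1}\Psi\cO_p)[-1]
\]
and $u$ the canonical map. By (b), the pair $(i^*N,i^*u)$ is isomorphic to
$(i^*e,i^*\kappa)$. The extension principle, applied to functors with values in
$\D(E)$, shows that the extension is admissible. It is almost regular and
induces $\phi$. Repeating this step, we reach $m(Y)=m(Y')$.

Now $\Gamma$ takes values in $\D_\cC$, so the triangle~\eqref{Gam} splits on
each object. Let $\lambda$ be the total length of the cohomology of
$\Gamma(\cO_E)$. If $\lambda=0$, then $\Gamma$ kills all line bundles, and $\Psi$
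is regular. Otherwise let $M$ be a simple subsheaf of the lowest nonzero
cohomology sheaf, in degree $a$. The nonzero finite-dimensional $A$-module
$\Hom(M[-a],\Gamma(\cO_E))$ contains an element $v\ne0$ killed by the maximal
ideal of some point $p$. Then $v$ factors as
\[
M[-a]\xrightarrow{u_0}\Gamma(\cO_p)[-1]\to\Gamma(\cO_E),
\]
and the cone of $v$ has total length $\lambda-1$.

We blow up both $Y'$ and $Y$ at $p$. Denoting the blow-up of $Y$ by $\pi$ and
its exceptional sheaf by $e$, we extend $\pi^*\Psi$ by the pair
\[
N=e\oplus\pi^*M[-a],\qquad
u=\kappa\oplus\pi^*u_0\colon N\to\pi^*\bigl(\cO_p\oplus\Gamma(\cO_p)\bigr)[-1].
\]
Its restriction to $E$ is $(i^*e,i^*\kappa)$. So the extension $\tilde\Psi$ is
admissible, and again it is almost regular and induces $\phi$.
Using~\eqref{total} on both surfaces, we find
\[
\tilde\Psi\cO_E\cong\cO_E\oplus\pi^*{\rm cone}(v).
\]
By Lemma~\ref{C}(iv), the new value of $\lambda$ is $\lambda-1$. The lemma
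follows by induction.
\end{proof}

\section{Regular functors and equivalences}

Throughout this section $\Psi\colon\D(Y')\to\D(Y)$ is regular. We write $\cC'$
and $\cC$ for the categories $\cC(Y')$ and $\cC(Y)$, and $\Psi^R$ for the right
adjoint of $\Psi$. Admissibility shows that $\Psi$ maps $\D_{\cC'}$ to $\D_\cC$.
Regularity and Lemma~\ref{C}(i) show that $\Psi^R$ maps $\D_\cC$ to $\D_{\cC'}$.
We fix ample classes $H'$ and $H$, and put
\[
F_n=\cO(nH').
\]

\subsection{Exactness on sheaves disjoint from the curve}

\begin{lemma}\label{growth}
The sheaves $H^j(\Psi F_n)$ with $j\ne0$ have length $O(n)$, and their
composition factors belong to a finite set of simple objects of $\cC$ that is
independent of $n$. Moreover, there is a constant $c$ such that for large $n$
\[
-c\le H\cdot c_1(H^0(\Psi F_n))\le cn .
\]
\end{lemma}

\begin{proof}
Let $\rho_k\colon Y'\to Y'_k$ be the map to the $k$th surface in the tower. By
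\eqref{lb}, the bundle $F_n$ is obtained from the pullback of $\cO$, $\cO(1)$ or
$\cO(2)$ by $O(n)$ triangles. Their third terms have the form $\rho_k^*i_*\cL$,
with $\cL$ a line bundle on $E$. Each $\Psi\rho_k^*$ is almost regular. So
by~\eqref{Gam}, the object $\Psi\rho_k^*i_*\cL$ is an extension of $i_*\cL$ by an
object that depends only on $k$. The latter has torsion cohomology, by
Lemma~\ref{defect}.

The long exact sequences in $\coh U$ now give the assertions for $j\ne0$, these
sheaves being in $\cC$ by Lemma~\ref{shape}(i). We also get
$c_1(\Psi F_n)=O(n)$, and the upper bound follows.

For large $n$ there is a map $\cO\to F_n$ with nonzero restriction to $E$, by
(P3) and (P4). By admissibility it embeds the lattice
$H^0(\Psi\cO)/{\rm torsion}$ in $H^0(\Psi F_n)/{\rm torsion}$. This gives the
lower bound.
\end{proof}

\begin{lemma}\label{exact}
The functor $\Psi$ has a regular modification that takes $\cC'$ into $\cC$.
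\end{lemma}

\begin{proof}
It suffices to construct a regular modification with
$\Psi\cC'\subset\D^{\le0}$, in such a way that the property
$\Psi\cC'\subset\D^{\ge0}$ is preserved if it holds initially. Indeed, applying
the construction first to the dual functor achieves the latter property, by
(P4), and we then apply it once more.

Let $b$ be the largest degree in which some $\Psi M'$, $M'\in\cC'$, has
cohomology, and assume $b\ge1$. Then $\Psi^RM\in\D^{\ge-b}$ for all $M\in\cC$.
By Lemma~\ref{C}(iii), we have for each $M\in\cC$ and large $n$
\begin{equation}\label{test}
\Hom(\Psi F_n,M[j])=\Ext^1(F_n,H^{j-1}(\Psi^RM)),
\end{equation}
which vanishes for $j<1-b$. Letting $M$ run over the finite set in
Lemma~\ref{growth}, we deduce that $\Psi F_n\in\D^{\le b-1}$ for large $n$.

Choose simple sheaves $M'\in\cC'$, $M\in\cC$ and a nonzero map
$\Psi M'\to M[-b]$. It yields a natural transformation, whose fiber we call
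$\Psi_1$:
\begin{equation}\label{mod}
\Psi_1Z\to\Psi Z\to M[-b]\otimes\RHom(Z,M')^* .
\end{equation}
The last term lies in $\D_\cC$ and vanishes on points, so $\Psi_1$ is a regular
modification of $\Psi$. If $Z$ is a simple object of $\cC'$, the last term lies
in degrees $b-2,b-1,b$. Its cohomology in degree $b$ is zero unless $Z\cong M'$,
in which case $H^b(\Psi Z)$ maps onto it. Hence $\Psi_1\cC'\subset\D^{\le b}$.
Since $b-1\ge0$, the property $\Psi\cC'\subset\D^{\ge0}$ is preserved as well.

Next take $Z=F_n$ with $n$ large. The last term of~\eqref{mod} is
$M\otimes V_n^*[1-b]$, where $V_n=\Ext^1(F_n,M')$ has dimension at least
$n-O(1)$. The chosen map corresponds to an inclusion
$M'\subset H^{-b}(\Psi^RM)$. By~\eqref{test} and Lemma~\ref{C}(iii), it induces
an injection
\[
V_n\to\Hom(H^{b-1}(\Psi F_n),M).
\]
As $M$ is simple, we get an exact sequence
\[
0\to H^{b-1}(\Psi_1F_n)\to H^{b-1}(\Psi F_n)\to M\otimes V_n^*\to0 .
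\]
Thus passing from $\Psi$ to $\Psi_1$ lowers the number
\[
\limsup_{n\to\infty}\frac1n\,H\cdot c_1(H^{b-1}(\Psi F_n))
\]
by at least $1$. By Lemma~\ref{growth}, this number is finite and nonnegative
for every regular functor. So after finitely many steps $b$ decreases, and after
finitely many more we have $b\le0$.
\end{proof}

\subsection{The equivalence}

\begin{lemma}\label{equiv}
Assume that $\Psi$ is regular, that it takes $\cC'$ into $\cC$, and that
$m(Y')=m(Y)$. Then $\Psi$ restricts to an equivalence $\coh Y'\to\coh Y$.
\end{lemma}

\begin{proof}
For $M\in\cC$ and $M'\in\cC'$, the complex
$\RHom(M',\Psi^RM)=\RHom(\Psi M',M)$ lies in degrees $0,1,2$. By~\eqref{CY} and
Lemma~\ref{C}(ii), $\Psi^RM$ is a sheaf. Let $Q$ be the cone of
$\id\to\Psi^R\Psi$. It follows that
\begin{equation}\label{Qamp}
QM'\in\D_{\cC'}^{[-1,0]},\qquad M'\in\cC'.
\end{equation}

Admissibility gives $\Psi^R\cO_p\cong\cO_p$. The unit
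$\cO_p\to\Psi^R\Psi\cO_p\cong\cO_p$ is nonzero, so $Q\cO_p=0$. Hence the left
adjoint $Q^L$ takes values in $\D_{\cC'}$. Since $\D(Y')$ is generated by
finitely many objects, only finitely many simple sheaves $M'$ occur in the
cohomology of these values.

For all of these $M'$ and large $n$, the complex
\[
\RHom(Q^LF_n,M')=\RHom(F_n,QM')
\]
lies in degrees $0$ and $1$, by~\eqref{Qamp} and Lemma~\ref{C}(iii). If
$Q^LF_n$ were nonzero, Lemma~\ref{C}(ii) would give two nonzero groups of this
kind whose degrees differ by at least $2$. Therefore $Q^LF_n=0$ for large $n$.
This means that $\RHom(F_n,QZ)=0$ for every $Z$ and large $n$. By duality, Serre
duality and ampleness, $QZ=0$. Thus $\Psi$ is fully faithful.

The kernel of $\Psi^R$ is orthogonal to all points, so it lies in $\D_\cC$. If
it is nonzero, it contains a simple sheaf $M$, since $\Psi^R$ is exact on $\cC$.
But the Grothendieck group of this kernel is a direct summand of that of $Y$, of
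rank $m(Y)-m(Y')=0$. This contradicts $c_1(M)\neq0$. So $\Psi$ is an
equivalence of derived categories, with inverse $\Psi^R$.

If $L$ is a line bundle on $Y'$ and $M\in\cC$, then
$\RHom(M,\Psi L)=\RHom(\Psi^RM,L)$ lies in degrees $1$ and $2$. By
Lemma~\ref{shape}(i), $\Psi L$ is a sheaf. Every sheaf has a left resolution by
sums of line bundles, and $\Psi$ has bounded amplitude. Hence $\Psi$ preserves
$\D^{\le0}$. The same argument applies to $\Psi^{-1}$, so $\Psi$ preserves the
hearts.
\end{proof}

We collect the outcome of Sections~3 and~4 in a theorem.

\begin{theorem}\label{main}
Let $\phi\colon\C(X')\to\C(X)$ be an immediate homomorphism. Then there are
iterated blow-ups $Y'\to X'$ and $Y\to X$, with $m(Y')=m(Y)$ as large as desired,
and an admissible equivalence $\coh Y'\to\coh Y$ whose action on function fields
agrees with $\phi$ up to an inner automorphism. In particular, $\phi$ is onto.
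\end{theorem}

\begin{proof}
Lemmas~\ref{reg}, \ref{exact} and~\ref{equiv} yield an admissible equivalence
that induces $\phi$. It preserves ranks, so it defines an isomorphism $\psi$ of
function fields. Comparing generic fibers, we get nonzero $c_n\in\C(X)$ with
$\psi(w)=c_{n+1}\phi(w)c_n^{-1}$ for $w\in W_n$. Since $1\in W_n$, all $c_n$ are
equal. The spaces $W_n$ generate $\C(X')$, so $\psi$ and $\phi$ are conjugate.
\end{proof}

\section{The maps between skew fields of Sklyanin type}

\subsection{Factorization and endomorphisms}

Lemma~\ref{val} in Appendix~B characterizes the ring $R$ in terms of the skew
field alone. Every $\C$-algebra isomorphism between function fields of planes is
therefore immediate, and Theorem~\ref{main} gives our first main result.

\begin{theorem}\label{zar}
Let $X'$ and $X$ be Sklyanin planes with translations of infinite order. Up to
an inner automorphism, every $\C$-algebra isomorphism $\C(X')\to\C(X)$ is induced
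by an equivalence $\coh Y'\simeq\coh Y$ between iterated blow-ups of $X'$ and $X$
at points of their elliptic curves.
\end{theorem}

Surjectivity was not assumed in Theorem~\ref{main}, and this leads to the second
main result.

\begin{theorem}\label{dix}
Every $\C$-algebra endomorphism of $\C(X)$ is an automorphism.
\end{theorem}

\begin{proof}
Let $\phi$ be an endomorphism and $\nu$ the normalized valuation of $R$. The
valuation $\nu\circ\phi$ has commutative residue field. It is nontrivial because
$\C(X)$ is not commutative. By Lemma~\ref{val}, it equals $k\nu$ for some integer
$k\ge1$. The induced map of residue fields comes from a nonconstant morphism
$f\colon E\to E$. Conjugating by the image of a uniformizer, we find
\[
f(p+k\delta)=f(p)+\delta .
\]
Write $f$ as a translate of a group endomorphism $f_0$. Then $kf_0-1$ kills the
point $\delta$ of infinite order, so $kf_0=1$. Taking degrees gives $k=1$, and
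$f$ is a translation. Thus $\phi$ is immediate, and Theorem~\ref{main} applies.
\end{proof}

\subsection{Quadratic transformations}

In this subsection we use three further results from~\cite{Rai16,Rai19}. A class
is \emph{effective} if it is $c_1$ of a torsion sheaf.

\medskip\noindent
(P8) The class $h$ pairs nonnegatively with all effective classes, and $h$ and
the $e_j$ are effective.

\smallskip\noindent
(P9) A torsion-free exceptional sheaf of rank one is a line bundle.

\smallskip\noindent
(P10) Suppose that one of the roots $e_j-e_{j+1}$ or $h-e_1-e_2-e_3$ is not
effective. Then $Y$ has a second presentation as an iterated blow-up of a plane,
whose standard basis is the reflection of the given one in this root. For
$e_j-e_{j+1}$ the map to the plane is unchanged. For $h-e_1-e_2-e_3$ the two
presentations share the surface $Y_3$.

\medskip
In the last case we obtain an isomorphism between the function fields of two
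planes, well defined up to inner automorphisms. This is what we mean by a
\emph{quadratic transformation}, cf.~\cite{PV16}.

\begin{theorem}\label{noe}
Every $\C$-algebra isomorphism $\C(X')\to\C(X)$ is a composite of quadratic
transformations, an isomorphism induced by an equivalence of planes, and an
inner automorphism.
\end{theorem}

\begin{proof}
Let $\Psi$ be the equivalence of Theorem~\ref{main}, with $m\ge3$. It preserves
torsion sheaves, points and Euler characteristics. Hence it induces an isometry
of the lattices of classes that preserves $E$ and effectivity. Let
$\xi=dh-\sum a_je_j$ be the image of the class $h$ of $Y'$. Then
\begin{equation}\label{hom}
d^2-\sum a_j^2=1,\qquad 3d-\sum a_j=3,
\end{equation}
and $\xi$ pairs nonnegatively with all effective classes. In particular,
$d\ge0$ and $a_j\ge0$ in every presentation of $Y$.

If $\xi$ pairs negatively with one of the roots in (P10), that root is not
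effective, and we pass to the reflected presentation. This either lowers $d$, or
keeps $d$ and removes an inversion from the sequence $(a_j)$. After finitely
many steps we have
\[
a_1\ge a_2\ge\cdots\ge a_m\ge0,\qquad d\ge a_1+a_2+a_3 .
\]
Noether's classical estimate now applies. By~\eqref{hom},
\begin{align*}
1-3a_3&=d(d-3a_3)-\sum_ja_j(a_j-a_3)\\
&\ge(d-a_1)(a_1-a_3)+(d-a_2)(a_2-a_3)\ge0 .
\end{align*}
So $a_3=0$ and $2d\le3d-a_1-a_2=3$, which gives $\xi=h$.

By (P9), the objects $\Psi\cO(n)$ are line bundles, and their classes have the
form $\xi_0+nh$. By~\eqref{lb}, they are the images of the bundles $\cO(n+k_0)$
on the new plane under one functor
$\Theta^{k_m}\pi_m^*\cdots\Theta^{k_1}\pi_1^*$. This functor is fully faithful,
and $g$ identifies it with the pullback on generic fibers. Hence $\Psi$
identifies the algebra $(S_{kn})$ of $X'$ with that of the new plane, up to a
shift of indices. This gives an equivalence of planes that induces the remaining
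factor of the isomorphism.
\end{proof}

\subsection{The relation to difference operators}

We add a remark on the meaning of Theorem~\ref{noe} for the
operators~\eqref{gen}. It relies on the dictionary of~\cite{Rai16} and is not
used elsewhere. The ruling $h-e_1$ of a surface realizes its function field by
fractions of symmetric elliptic difference operators. The moves in (P10) that
fix this ruling act by gauge transformations with products of elliptic gamma
functions. Only the reflection in $e_1-e_2$ changes the ruling. Up to gauge, it
is the generalized Fourier transformation with kernel~\eqref{ker}. In these
terms, the above proof says that the gauge transformations and the kernel
identities of~\cite{RR13} generate all isomorphisms of the skew fields, apart
from isomorphisms of planes and inner automorphisms.

\appendix
\section{Proof of Lemma~\ref{almost}}

We begin with a construction that applies to any admissible functor $\Psi$ on
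the derived category of a plane. The lattices
$\bar L_n=H^0(\Psi\cO(n))/{\rm torsion}$ form a system. Fix an integer $a$ and
put
\[
L_n=S_{an}\bar L_a\subset\bar L_n,\qquad n\ge a .
\]
Since $S_{an}\cL_a=\cL_n$, the quotients $\bar L_n/L_n$ lie in $\cC$. So for each
$n\ge a$, the terms $L_n,L_{n+1},L_{n+2}$ define a modification of $\Psi$.
By~\eqref{res}, it takes $\cO_p$ to the complex
\begin{equation}\label{kos}
L_n\to L_{n+1}^2\to L_{n+2},
\end{equation}
placed in degrees $-2,-1,0$. Both arrows are nonzero on $E$. Hence the first is
injective, and the cohomology is torsion. By Lemma~\ref{shape}(ii), the middle
cohomology vanishes as soon as it is supported on $E$. We shall use this
construction twice.

\medskip\noindent
\emph{Step 1.} We start from the given functor, and show that for large $n$ the
complex~\eqref{kos} is exact in the middle for all but finitely many $p$.

Since $\Psi$ induces $\phi$, we may view the $L_n$ as subsheaves of $\cK$, with
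the $S_{kn}$ acting through $\phi$. The torsion objects
\[
N_n=L_n/g_{n-3}L_{n-3}\in\coh U,\qquad n\ge a+3,
\]
form a module over $B=(\Hom(\cL_k,\cL_n))$ that is generated by $N_{a+3}$. A
composition series of $N_{a+3}$ induces a finite filtration of this module.
Simple objects have endomorphism ring $\C$, so the layers have the form
$M\otimes P$, with $M$ simple and $P$ a cyclic $B$-module.

By the theorem of Artin and Van den Bergh~\cite{AV90}, there is a coherent sheaf
$\mathcal P$ on $E$ with $P_n=H^0(\mathcal P\otimes\cL_n)$ for large $n$. The only
base point of $W_{n,p}$ is $p$, so a section killed by $W_{n,p}$ is supported at
$p$. Consequently, for large $n$ and for $p$ outside a finite set, no nonzero
subobject of $N_n$ is killed by $W_{n,p}$.

Let $\tilde L\supset L_n$ be the largest subsheaf of $\cK$ with
$W_{n,p^+}\tilde L\subset L_{n+1}$. The middle cohomology of~\eqref{kos} is
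$\tilde L/L_n$. From~\eqref{W} we obtain
\[
g_n\tilde L\subset L_{n+3},\qquad W_{n+3,p}\,g_n\tilde L\subset g_{n+1}L_{n+1}.
\]
Thus $g_n$ embeds $\tilde L/L_n$ in $N_{n+3}$ as a subobject killed by
$W_{n+3,p}$. For $n$ and $p$ as above, $\tilde L/L_n$ is therefore supported on
$E$, and hence zero. We have found a modification $\Psi_1$ that takes three
consecutive line bundles to lattices, and almost all points to torsion sheaves.

\medskip\noindent
\emph{Step 2.} Let $\Psi_2$ be the dual of $\Psi_1$. It suffices to find an
almost regular modification of $\Psi_2$, so we now work on the opposite
surfaces.

The dual of a lattice $L$ lies in $\D^{\le0}$. Indeed, its top cohomology would
otherwise give a nonzero map $L^\vee\to M[-t]$ with $t\ge1$ and $M\in\cC$. Dually
we would get a nonzero map $M^*[t-1]\to L$ with $M^*$ a torsion sheaf, which is
impossible. Hence there is an $a$ such that $\Psi_2$ takes $\cO(a-1)$, $\cO(a)$
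and $\cO(a+1)$ into $\D^{\le0}$. We apply the construction to $\Psi_2$ with
this~$a$.

By~\eqref{res}, the sheaf $H^0(\Psi_2\cO_p)$ maps onto
$\bar L_{a+1}/W_{a,p}\bar L_a$. By Step~1 and (P4), it is zero-dimensional for
almost all $p$. For these $p$, the subsheaf $L_{a+1}/W_{a,p}L_a$ is
zero-dimensional too. The first relation in~\eqref{W} shows that
$L_{n+2}/W_{n+1,p}L_{n+1}$ is a quotient of three copies of $L_{n+1}/W_{n,p}L_n$.
So for these $p$ and all $n\ge a$, the cohomology of~\eqref{kos} in degree $0$ is
zero-dimensional.

Put $d_n=H\cdot c_1(L_n)$, and let $Z_{n,p}$ be the middle cohomology
of~\eqref{kos}. Then
\[
d_n-2d_{n+1}+d_{n+2}=-H\cdot c_1(Z_{n,p})\le0 .
\]
On the other hand, $d_{n+1}\ge d_n$, because $L_n$ embeds in $L_{n+1}$. A concave
nondecreasing sequence of integers is eventually linear. For large $n$, the
sheaves $Z_{n,p}$ are therefore zero-dimensional, and hence zero. The
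complex~\eqref{kos} is then a zero-dimensional sheaf, and by
Lemma~\ref{shape}(ii) this sheaf is $\cO_p$. So the corresponding modification is
almost regular.\qed

\section{The valuation along the elliptic curve}

The following result is essentially due to Artin~\cite{Art97}. We prove it in
the form that is used in Section~5.

\begin{lemma}\label{val}
Let $V\subset\C(X)$ be the ring of a nontrivial discrete valuation that is
trivial on $\C$ and has commutative residue field. Then $V=R$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $V$. Choose nonzero $c_n\in\C(X)$ for
$n\ge0$, with $c_0=1$, such that $c_{n+1}W_nc_n^{-1}$ lies in $V$ and contains a
unit. These subspaces make $\bigoplus_{n\ge0}V$ into a graded $S$-module. Its
reduction modulo $\mathfrak m$ is a point module over the field $V/\mathfrak m$.
By~\cite{ATV90}, it corresponds to a point of $E$ with values in this field.

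Suppose that this point lies over a closed point of $E$, with point module $P$.
For each $k$, the module $M=\bigoplus_nV/\mathfrak m^k$ has a finite filtration
whose layers are direct sums of copies of $P$. Modulo sums of bounded modules,
$P$ and its shift by three are non-isomorphic simple objects, since
$\delta\ne0$. So the image of the central element $g$ on $M$ is a sum of bounded
modules. But $M$ has no nonzero bounded submodule, because each $W_n$ contains an
element acting as a unit. Hence $c_3g_0\in\mathfrak m^k$ for all $k$, which
contradicts $g_0\ne0$.

The point therefore lies over the generic point of $E$. This means that $c_nb$ is
a unit of $V$ for every $b\in S_{0n}$ that is not a multiple of $g$. It follows
that $b^{-1}a\in V$ for all $a\in S_{0n}$, so $R\subset V$. Since $R$ is a
maximal proper subring of $\C(X)$, we have $R=V$.
\end{proof}

\end{document}
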